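\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{\large\bf Affine Fourier restriction at the Stein--Tomas exponent\\ for arbitrary smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $p=2(n+1)/(n+3)$ the Fourier transform maps $L^p(\R^n)$ to $L^p$ of the affine surface measure of any compact smooth hypersurface, in every dimension. No convexity, symmetry or finite type condition is imposed, and we find the critical power of the curvature for this inequality. In $\R^4$ we prove the $L^2$ estimate of Stein and Tomas for every compact smooth hypersurface, with any power of the curvature larger than the affine one.
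\end{abstract}

\noindent\textbf{MSC-2020:} 42B10, 42B20, 35B45, 14P10
\tableofcontents

\section{Introduction and main results}
Let $S\subset\R^n$, $n\ge3$, be a compact $C^\infty$ hypersurface, possibly with boundary. Its affine surface measure is
\[
d\mu=|K|^{\frac1{n+1}}\,dS,
\]
where $K$ is the Gaussian curvature and $dS$ is the area measure. Throughout the paper
\[
p=\frac{2(n+1)}{n+3}.
\]
When $K$ does not vanish, the theorem of Stein and Tomas \cite{To,St} states that $f\mapsto\hat f|_S$ is bounded from $L^p(\R^n)$ to $L^2(dS)$. The affine restriction problem asks whether the restriction estimates of curved hypersurfaces hold for all $S$ once $dS$ is replaced by $d\mu$, or by $|K|^\eps d\mu$. For questions of this kind see \cite{KPV,CZ}.

For plane curves the problem was solved by Sj\"olin \cite{Sj}, who also showed that the factor $|K|^\eps$ is needed for general smooth curves. In higher dimensions many results rely on a special structure, such as rotation invariance \cite{Sh} or homogeneity \cite{CKZ}. Oberlin \cite{Ob} obtained an estimate in every dimension under a multiplicity hypothesis alone, at the exponent $4/3$, which is smaller than $p$ when $n\ge4$. For arbitrary smooth surfaces in $\R^3$, Li \cite{Li} proved the Stein--Tomas estimate with the measure $|K|^\eps d\mu$, building on the decoupling theory of Li and Yang \cite{LY}. To our knowledge, for $n\ge4$ no estimate with the measure $d\mu$ or $|K|^\eps d\mu$ was known for general $S$ at the exponent $p$.

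Our first result holds in all dimensions.

\begin{thm}\label{thm1}
Let $S\subset\R^n$ be a compact smooth hypersurface and let $\gamma>\frac1{n+3}$. Then
\begin{equation}\label{eq1}
\int_S|\hat f|^p\,|K|^\gamma\,dS\le C_{S,\gamma}\|f\|_{L^p(\R^n)}^p,\qquad f\in\mathcal S(\R^n).
\end{equation}
In particular $\|\hat f\|_{L^p(\mu)}\le C_S\|f\|_{L^p}$.
\end{thm}

In dimension four, where $p=10/7$, we reach the target space $L^2$.

\begin{thm}\label{thm2}
Let $S\subset\R^4$ be a compact smooth hypersurface and let $\gamma>\frac15$. Then
\begin{equation}\label{eq2}
\int_S|\hat f|^2\,|K|^\gamma\,dS\le C_{S,\gamma}\|f\|_{L^{10/7}(\R^4)}^2,\qquad f\in\mathcal S(\R^4).
\end{equation}
Moreover $\|\hat f\|_{L^2(\mu)}\le C_{S,p_1}\|f\|_{L^{p_1}}$ for $1\le p_1<10/7$.
\end{thm}

Neither of the thresholds $\frac1{n+3}$ and $\frac15$ can be lowered, as Example 1 of Section \ref{sec4} shows.

\begin{cor}\label{cor}
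For every compact smooth $S\subset\R^n$ and $1\le p_1\le\frac{2(n+3)}{n+7}$ one has $\|\hat f\|_{L^2(\mu)}\le C_S\|f\|_{L^{p_1}}$.
\end{cor}
\begin{proof}
Interpolate the $L^p\to L^p(\mu)$ bound, with weight $p/2$, and the trivial $L^1\to L^\infty(\mu)$ bound. This gives the largest value of $p_1$. The others follow by interpolation with $p_1=1$, since $\mu$ is finite.
\end{proof}

\begin{rem}
For $n\ge5$ we do not obtain the $L^2$ estimate up to the exponent $p$. The only step of the proof of Theorem \ref{thm2} that needs $n=4$ is Lemma \ref{thin}. We make no claim at the threshold values of $\gamma$.
\end{rem}

\noindent\textbf{Notations.} We set
\[
d=n-1,\qquad q=p'=\frac{2(d+2)}d,\qquad \theta=\frac12-\frac1q=\frac1{d+2},
\]
so that $1/q=d\theta/2$. For a real function $\varphi$ on $\R^d$ we write $H_\varphi=\det\operatorname{Hess}\varphi$ and
\[
E_\varphi g(t,x)=\int e^{i(x\cdot\xi+t\varphi(\xi))}g(\xi)\,d\xi .
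\]
A \emph{box} is an image of $Q=[0,1]^d$ under an invertible affine map. The space of real polynomials of degree at most $k$ is $\mathcal P_k$, with the norm $\|P\|=\sup_Q|P|$. The \emph{spectrum} of a function is the support of its Fourier transform.

\section{Preliminary results}
We replace the surface by a polynomial graph and rescale boxes to the unit cube. The normalized polynomials form a compact set. Near each of them the cube splits into a nondegenerate part, a thin neighbourhood of an algebraic set, and a part where the graph is nearly developable. The Stein--Tomas theorem handles the first part. We show that the other two can be cut into smaller boxes at a cost smaller than any power of the gain in volume.

The idea of decoupling near the zeros of the Hessian determinant and then rescaling is due to Li and Yang \cite{LY,LY2}, and its use for affine restriction to Li \cite{Li}. We use two decoupling theorems. That of Bourgain and Demeter is recalled in Appendix \ref{appA}. The other is due to Guth, Maldague and Oh, and we need it in the following form.

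\begin{thm}[\cite{GMO}]\label{gmo}
Let $h$ be smooth near $[0,1]^2$, let $2\le q\le4$ and $\beta>0$. There is $C$ such that for $0<\delta<1/2$ there is a finite family of parallelograms $\tau$, with overlap at most $C\delta^{-\beta}$, having the following properties. On each $\tau\cap[0,1]^2$ the function $h$ is within $C\delta$ of an affine function. If $f$ has spectrum in $\{\xi'\in[0,1]^2,\ |\xi_3-h(\xi')|\le\delta\}$ and $\hat f_\tau=1_{\tau\times\R}\hat f$, then
\[
\|f\|_{L^q(\R^3)}\le C\delta^{-\beta}\Big(\sum_\tau\|f_\tau\|_{L^q(\R^3)}^2\Big)^{1/2}.
\]
\end{thm}

Fix $k\ge2$ and $0<\eps<\theta$. Let $P\in\mathcal P_k$ and $\sigma,R>0$. For a bounded measurable set $U$, let $\Lambda_R(U)$ be the norm of
\[
E_P:L^2(U)\to L^q([0,R]\times\R^d).
\]
It is the same on every time interval of length $R$. The Hausdorff--Young and H\"older inequalities give
\begin{equation}\label{HY}
\Lambda_R(U)\lesssim R^{1/q}|U|^\theta .
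\end{equation}

\begin{defi}
A \emph{continuation} of $(P,\sigma,R)$ is a pair of measurable functions $\varphi:\R^d\to\R$ and $\chi:\R^d\to[0,1]$, with $\chi$ of bounded support, such that
\[
|H_P|\ge\sigma\quad\text{and}\quad|\varphi-P|\le R^{-1}\qquad\text{on }\{\chi\ne0\},
\]
\[
|E_\varphi\chi(t,x)|\le\sigma^{-1/2}|t|^{-d/2}\qquad\text{for }|t|\ge R,\ x\in\R^d.
\]
\end{defi}

\begin{lem}\label{glue}
Let $(\varphi,\chi)$ be a continuation of $(P,\sigma,R)$. Let $\psi\in C_0^\infty$ satisfy $0\le\psi\le1$ and $\psi=1$ on $U$. Then for $g\in L^2(U)$
\[
\|E_\varphi(\chi^{1/2}g)\|_{L^q(\R^{1+d})}\lesssim\Big(\Lambda_R(\{\psi\chi\ne0\})+\|\hat\psi\|_{L^1}^\theta\,\sigma^{-\theta/2}\Big)\|g\|_2 .
\]
\end{lem}
\begin{proof}
By duality it suffices to bound $\int\psi\chi|E_\varphi^*F|^2d\xi$ for $F\in L^{q'}$. Write $F=\sum F_I$, where $I$ runs through a partition of the time axis into intervals of length $R$.

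Put $\Lambda=\Lambda_R(\{\psi\chi\neq0\})$. Expanding $e^{it(\varphi-P)}$ in a power series shows that $E_\varphi$ has norm at most $e\Lambda$ from $L^2(\{\psi\chi\ne0\})$ to $L^q([0,R]\times\R^d)$. The same then holds on each $I$. Since $q'<2$, the pairs of equal or adjacent intervals contribute $O(\Lambda^2\|F\|_{q'}^2)$.

For $|t|\ge R$ the Fourier multiplier $\psi\chi e^{it\varphi}$ has norm at most $1$ on $L^2$, and norm $O(\|\hat\psi\|_1\sigma^{-1/2}|t|^{-d/2})$ from $L^1$ to $L^\infty$. Its norm from $L^{q'}$ to $L^q$ is therefore $O(\|\hat\psi\|_1^{2\theta}\sigma^{-\theta}|t|^{-2/q})$. The Hardy--Littlewood--Sobolev inequality in time bounds the remaining pairs.
\end{proof}

We prove the two theorems together, by means of a set function $A=A_{P,\sigma,R}$ and an exponent $r$.

\medskip
\noindent\textbf{Case I} (any $d\ge2$, $r=q$). Here $A(U)$ is the supremum of $\|E_\varphi(\chi^{1/2}g)\|_{L^q(\R^{1+d})}$ over all continuations of $(P,\sigma,R)$ and all $g$ in the unit ball of $L^q(U)$.

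\medskip
\noindent\textbf{Case II} ($d=3$, $r=2$). Here $A(U)=\Lambda_R(U\cap\{|H_P|\ge\sigma\})$.

\medskip
In both cases put $a=\frac12-\frac1r$. The function $A$ is increasing and subadditive in $U$, and nonincreasing in $\sigma$. It vanishes if $|H_P|<\sigma$ on $U$. For a box $B$ define
\[
\mathcal A=\sigma^{\theta/2}|B|^{-a}A(B),\qquad \V=\sigma^{1/2}R^{d/2}|B| .
\]

\begin{lem}\label{scale}
One has $\mathcal A\lesssim1+\V^\theta$. Let $T$ be an invertible affine map with Jacobian $J>0$ in absolute value, let $\ell$ be an affine function and let $\rho>0$. Then $\mathcal A$ and $\V$ are unchanged when $(P,\sigma,R,B)$ is replaced by
\[
\big(\rho^{-1}(P\circ T-\ell),\ J^2\rho^{-d}\sigma,\ \rho R,\ T^{-1}B\big).
\]
\end{lem}
\begin{proof}
In Case II the bound is \eqref{HY}. In Case I apply Lemma \ref{glue} with $\psi$ an affine image of a fixed cutoff, and then \eqref{HY} and $\|g\|_2\le|B|^a\|g\|_q$.

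The map $(\varphi,\chi)\mapsto(\rho^{-1}(\varphi\circ T-\ell),\chi\circ T)$ is a bijection between the continuations of the two triples. A change of variables shows that the old value of $A$ is $J^{\theta+a}\rho^{-1/q}$ times the new one. Since $1/q=d\theta/2$, the invariance follows.
\end{proof}

\begin{defi}
The triple $(P,\sigma,R)$ is \emph{controlled by} $(X,Y)\in[0,\infty)^2$ if
\[
A_{P,\sigma,\lambda R}(B)\le|B|^a\big(X(\lambda^{d/2}|B|)^\eps+Y\big)
\]
for all $0<\lambda\le1$ and all boxes with $|B|\le1$.
\end{defi}

\begin{lem}\label{thin}
Let $Z\subset\R^d$ be a compact semialgebraic set of dimension less than $d$, and let $\eta>0$. There are a bounded open set $U\supset Z$ and a constant $C$ such that
\[
A(U)\le\eta X+CY
\]
for every triple controlled by $(X,Y)$.
\end{lem}
\begin{proof}
We argue by induction on $m=\dim Z$, the empty set being trivial. Stratify $Z$ so that each stratum of dimension $m$ is the graph of a smooth semialgebraic map over an open subset of a coordinate $m$-plane \cite{BCR}. After a refinement, the first component of each of these maps has a Hessian of constant rank. Hence there is a compact semialgebraic $Z'\subset Z$, of dimension less than $m$, with the following property. Near each point of $Z\setminus Z'$, after a permutation of coordinates, $Z$ lies in a graph $\xi_d=h(\xi')$, where $h$ is smooth and its Hessian has constant rank $s\le d-1$.

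The induction hypothesis gives $U'\supset Z'$ with $A(U')\le\frac\eta2X+CY$. The compact set $Z\setminus U'$ is covered by finitely many graphs as above, over small open sets $W$. It is enough to treat one set
\[
U_\delta=\{\xi'\in W,\ |\xi_d-h(\xi')|<\delta\}
\]
and to show that the coefficient of $X$ can be made arbitrarily small. If $g$ is supported in $U_\delta$, then at each fixed time the function whose norm defines $A$ has spatial spectrum in $\overline{U_\delta}$. We decouple at fixed time, with $\beta=\eps/4$, and integrate in time.

In Case I, Lemma \ref{plank} partitions $U_\delta$ into sets contained in boxes of volume $O(\delta^{1+s/2})$. The $q$th powers of the norms of the pieces of $g$ add up to $\|g\|_q^q$, and $a=\theta$. Thus
\[
A(U_\delta)\lesssim\delta^{-\beta-s\theta/2}\,\delta^{(1+s/2)\theta}(X\delta^\eps+Y).
\]
In Case II, the part of $U_\delta$ above each parallelogram of Theorem \ref{gmo} lies in a box of volume $O(\delta)$. Minkowski's inequality and the bound on the overlap give
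\[
A(U_\delta)\lesssim\delta^{-2\beta}(X\delta^\eps+Y).
\]
In both cases the coefficient of $X$ tends to $0$ with $\delta$.
\end{proof}

\begin{lem}\label{dev}
Let $P_0\in\mathcal P_k$ have a Hessian of constant rank $s$, with $1\le s\le d-1$, on an open set $O$. Every point of $O$ has a neighbourhood $W$ with the following property. For each $\eta>0$ there are $\delta_0>0$ and $C$ such that
\[
A(W)\le\eta X+C(Y+1)
\]
whenever $\|P-P_0\|\le\delta_0$, $R\ge1/\delta_0$, $|H_P|\ge\sigma$ on $O$, and $(P,\sigma,R)$ is controlled by $(X,Y)$.
\end{lem}
\begin{proof}
\textbf{Case I.} Take $W$ from Lemma \ref{plank}, with $h=P_0$ and $\beta=\eps/4$. Given $\delta$, if $\delta_0$ is small enough then every continuation satisfies $|\varphi-P_0|\le\delta$ on $W\cap\{\chi\ne0\}$. So the lemma applies, in space and time, to $E_\varphi(\chi^{1/2}g)$. The pieces lie in boxes of volume $O(\delta^{s/2})$, whence
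\[
A(W)\lesssim\delta^{-\beta-s\theta/2}\,\delta^{s\theta/2}(X\delta^{s\eps/2}+Y).
\]
It remains to fix $\delta$ small.

\medskip
\noindent\textbf{Case II.} The Hessian may be indefinite, so there is in general no $\ell^2$ decoupling into the pieces used above. We use instead the fact that different pieces travel at different velocities.

Take the coordinates $(v,z)$ of Appendix \ref{appA} for $h=P_0$. Let $W\Subset W^+\Subset O$ be small concentric cubes in these coordinates, with $W^+$ contained in a box of volume $1$. Let $L$ and $N$ be large integers. Implicit constants do not depend on them. The number $\delta_0$ will be small in terms of $N$.

Let $v_\tau$ run through the points of $N^{-1}\mathbb Z^s$ within $O(1/N)$ of the range of $v$ on $W$. Using fixed bump functions, choose
\[
\chi_\tau=\zeta(z)\,\vartheta(N(v-v_\tau))\ge0,\qquad \tilde\chi_\tau=\tilde\zeta(z)\,\tilde\vartheta(N(v-v_\tau)),
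\]
so that $1_W\le\sum\chi_\tau\le1_{W^+}$ and $\tilde\chi_\tau=1$ on $\supp\chi_\tau$. The supports of the $\tilde\chi_\tau$ have bounded overlap, and each lies in a box $B_\tau$ of volume $O(N^{-s})$.

In the affine coordinates $(y,z)$ of \eqref{yl} centred at $v_\tau$, the difference $v-v_\tau$ is smooth and vanishes at $y=0$. Hence the $\tilde\chi_\tau$, as functions of $(Ny,z)$, form a bounded set in $C_0^\infty$. So $\Pi_\tau=\tilde\chi_\tau(D_x)$ is convolution with a function of $L^1$ norm $O(1)$. For large $R$, the $L^1$ norm of this function outside $\{|x|\le R/N\}$ is at most $N^{-d}$.

The gradient of $P_0$ depends only on $v$, and its first $s$ components are $v$. Let $c_\tau$ be its value at $v_\tau$. The $c_\tau$ are $1/N$-separated, and for small $\delta_0$ we have $|\nabla P-c_\tau|\le C_1/N$ on $\supp\chi_\tau$.

Let $F$ be supported in $[0,R]\times\R^d$ with $\|F\|_{q'}=1$. Write $F=\sum F_I$ over $L$ consecutive time intervals of length $R/L$. We must bound
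\begin{equation}\label{pairs}
\sum_{I,I'}\sum_\tau\int\chi_\tau\,E_P^*F_I\,\overline{E_P^*F_{I'}}\,d\xi .
\end{equation}
Equal and adjacent intervals contribute at most $3\Lambda_{R/L}(W^+)^2$.

Fix any other pair, and write $f=F_I$ and $f'=F_{I'}$. For $j\in\mathbb Z^d$ let $f_{\tau,j}$ be the restriction of $\Pi_\tau f$ to the tube
\[
\{(t,x):\ x+tc_\tau\in 2C_1RN^{-1}(j+[0,1)^d)\},
\]
and define $f'_{\tau,j}$ in the same way. In the term $\tau$ of \eqref{pairs} we may replace $f$ by $\sum_jf_{\tau,j}$ and $f'$ by $\sum_{j'}f'_{\tau,j'}$. The kernel of that term is $E_P\chi_\tau(t'-t,x'-x)$. Integration by parts gives, for every $M$,
\[
|E_P\chi_\tau(t,x)|\le C_{N,M}|x+tc_\tau|^{-M}\qquad\text{if }|t|\le R,\quad|x+tc_\tau|\ge2C_1R/N .
\]
By Young's inequality, the indices with $|j-j'|_\infty>1$ contribute at most a constant $C_N$. Since $|H_P|\ge\sigma$ on $\supp\chi_\tau$, the other indices contribute at most $\max_\tau A(B_\tau)^2\,\Sigma_{q'}$, where
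\[
\Sigma_b=\sum_\tau\sum_{|j-j'|_\infty\le1}\|f_{\tau,j}\|_b\|f'_{\tau,j'}\|_b .
\]
We claim that, for all $f$ and $f'$ supported over $I$ and $I'$,
\begin{equation}\label{bil}
\Sigma_b\lesssim L^d\|f\|_b\|f'\|_b,\qquad1\le b\le2 .
\end{equation}
For $b=2$ this follows from the Cauchy--Schwarz inequality and the bounded overlap of the $\tilde\chi_\tau$. For $b=1$, the bounds on the kernel of $\Pi_\tau$ give
\[
\Sigma_1\lesssim\iint|f(t,x)||f'(t',x')|\Big(1+\#\big\{\tau:\ |x-x'+(t-t')c_\tau|\lesssim R/N\big\}\Big).
\]
As $|t-t'|\ge R/L$, the $c_\tau$ that are counted lie in a ball of radius $O(L/N)$, so there are $O(L^d)$ of them. Finally, $\Sigma_b$ is the norm in $\ell^1(L^b)$ of the family $(f_{\tau,j}\otimes f'_{\tau,j'})$, which is bilinear in $(f,f')$. Bilinear complex interpolation proves \eqref{bil}.

There are at most $L^2$ pairs of intervals. Using the control by $(X,Y)$, we obtain
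\[
A(W)\lesssim\big(L^{-d\eps/2}+L^{1+d/2}N^{-s\eps}\big)X+C_{L,N}(Y+1).
\]
Choose first $L$, then $N$, and then $\delta_0$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}
Both theorems will follow from a uniform estimate for polynomials.

\begin{prop}\label{main}
In Cases I and II, one has $\mathcal A\le C_{d,k,\eps}(1+\V^\eps)$ for all $P\in\mathcal P_k$, all $\sigma,R>0$ and all boxes $B$.
\end{prop}
\begin{proof}
By Lemma \ref{scale} there is $C_0\ge1$ such that $\mathcal A\le C_0$ when $\V\le1$. Fix $\V_0>1$. Let $\Gamma\ge0$ be the least constant such that
\begin{equation}\label{Gam}
\mathcal A\le C_0+\Gamma\V^\eps\qquad\text{for all }(P,\sigma,R,B)\text{ with }\V\le\V_0 .
\end{equation}
It is finite by the same lemma. We shall prove that
\begin{equation}\label{goal}
\mathcal A\le\tfrac12\Gamma\V^\eps+C\qquad\text{when }1\le\V\le\V_0,
\end{equation}
with $C$ independent of $\V_0$. This gives $\Gamma\le\frac12\Gamma+C$, and the proposition follows as $\V_0\to\infty$.

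\medskip
\noindent\textbf{Step 1: normalization.} We may assume $A(B)\ne0$. By Lemma \ref{scale} we may also assume that $B=Q$, that $P$ has no terms of degree $0$ or $1$, and that $\|P\|=1$. Then $\sigma\le\|H_P\|\lesssim1$. By \eqref{Gam}, for every $\sigma'\le\sigma$,
\begin{equation}\label{ctrl}
(P,\sigma',R)\ \text{ is controlled by }\ \big(\sigma'^{-\theta/2}\Gamma\V^\eps,\ \sigma'^{-\theta/2}C_0\big).
\end{equation}

Put $G=H_P/\|H_P\|$. The pair $(P,G)$ belongs to the compact set of pairs $(P_0,G_0)\in\mathcal P_k\times\mathcal P_{dk}$ of unit vectors in which $P_0$ has no affine part. It therefore suffices to prove \eqref{goal} for $(P,G)$ in a neighbourhood of a given $(P_0,G_0)$. The neighbourhood and the constant may depend on $(P_0,G_0)$, but not on $\V_0$.

We may also assume that $R$ exceeds any constant depending on $(P_0,G_0)$. Otherwise $\V$ is bounded, and so is $\mathcal A$ by Lemma \ref{scale}.

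\medskip
\noindent\textbf{Step 2: $H_{P_0}$ is not identically zero.} Apply Lemma \ref{thin} to $Z=Q\cap\{H_{P_0}=0\}$ with $\eta=1/4$. By \eqref{ctrl}, the resulting set $U$ satisfies
\begin{equation}\label{Ubd}
\sigma^{\theta/2}A(U)\le\tfrac14\Gamma\V^\eps+C .
\end{equation}
Choose a cutoff $\psi$ equal to $1$ on $Q\setminus U$ and compactly supported in $\{H_{P_0}\ne0\}$. For $P$ near $P_0$, the determinant $H_P$ is bounded away from zero near $\supp\psi$. The Stein--Tomas theorem \cite{St} gives $\Lambda_R(\supp\psi)\le C$, uniformly in $P$ and $R$. It follows, directly in Case II and by Lemma \ref{glue} in Case I, that $\sigma^{\theta/2}A(Q\setminus U)\le C$. This proves \eqref{goal}.

\medskip
\noindent\textbf{Step 3: $H_{P_0}$ is identically zero.} Let $s$ be the maximal rank of $\operatorname{Hess}P_0$, so that $1\le s\le d-1$. Apply Lemma \ref{thin} to
\[
Z=Q\cap\big(\{G_0=0\}\cup\{\operatorname{rank}\operatorname{Hess}P_0<s\}\big).
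\]
We again obtain an open set $U\supset Z$ satisfying \eqref{Ubd}. The compact set $Q\setminus U$ has a bounded open neighbourhood $O$ on which the rank is $s$ and $|G_0|\ge2c$, for some $0<c<1$. For $G$ near $G_0$ we have
\[
|H_P|\ge c\|H_P\|\ge c\sigma\qquad\text{on }O .
\]
Cover $Q\setminus U$ by neighbourhoods $W_1,\dots,W_m$ given by Lemma \ref{dev}. Apply that lemma to $(P,c\sigma,R)$ with $\eta=c^{\theta/2}/(4m)$. For $P$ near $P_0$ and $R$ large, \eqref{ctrl} gives
\[
\sigma^{\theta/2}A_{P,\sigma,R}(Q\setminus U)\le\sigma^{\theta/2}\sum_{i=1}^mA_{P,c\sigma,R}(W_i)\le\tfrac14\Gamma\V^\eps+C .
\]
Together with \eqref{Ubd}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
After a finite decomposition and affine changes of variables, $S$ is the graph over $Q$ of a smooth function $\varphi$. Then $|K|$ is comparable to $|H_\varphi|$. Put $\Omega_\sigma=Q\cap\{|H_\varphi|\ge\sigma\}$. We claim that, for every $\beta>0$,
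\begin{equation}\label{level}
\|E_\varphi g\|_{L^q(\R^{1+d})}\le C_\beta\,\sigma^{-\theta/2-\beta}\|g\|_r,\qquad g\in L^r(\Omega_\sigma),\quad0<\sigma\le1 .
\end{equation}

It is enough to consider small $\sigma$. Let $0<\eta<1$, and cover $Q$ by $O(\sigma^{-d\eta})$ cubes $Q'$ of side $\sigma^\eta$. For each of them Lemma \ref{stat} gives a polynomial $P$, of degree bounded in terms of $\eta$, and a continuation $(\varphi,\chi)$ of $(P,c\sigma,\sigma^{-20})$. Here $\chi=1$ on $Q'\cap\Omega_\sigma$ and $\supp\chi\subset2Q'$. Proposition \ref{main} gives
\[
A(2Q')\lesssim\sigma^{-\theta/2-10d\eps}.
\]
In Case I this bounds the norm of $E_\varphi:L^q(Q'\cap\Omega_\sigma)\to L^q$, by the definition of $A$. In Case II the same bound on $L^2(Q'\cap\Omega_\sigma)$ follows from Lemma \ref{glue}. Summing over the cubes, with $\eta$ and $\eps$ small, proves \eqref{level}.

By duality,
\begin{equation}\label{dual}
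\|\hat f(\xi,\varphi(\xi))\|_{L^{r'}(\Omega_\sigma)}\lesssim\sigma^{-\theta/2-\beta}\|f\|_p .
\end{equation}
Hence
\[
\int_S|\hat f|^{r'}|K|^\gamma dS\lesssim\sum_{\sigma=2^{-j}\le1}\sigma^{\gamma-r'\theta/2-r'\beta}\,\|f\|_p^{r'} .
\]
The series converges for small $\beta$ if $\gamma>r'\theta/2$. In Case I, $r'=p$ and $r'\theta/2=1/(n+3)$, which proves \eqref{eq1}. In Case II, $r'=2$ and $r'\theta/2=1/5$, which proves \eqref{eq2}.

Finally let $n=4$ and $p_1<10/7$. Interpolate \eqref{dual} with the trivial bound from $L^1$ to $L^2(\Omega_\sigma)$. The norm from $L^{p_1}$ to $L^2(\Omega_\sigma)$ is then $O(\sigma^{-\alpha(1/10+\beta)})$, where $\alpha<1$ depends only on $p_1$. For small $\beta$ the corresponding series with $\gamma=1/5$ converges.
\end{proof}

\section{Applications}\label{sec4}
\noindent\textbf{Example 1: an infinitely flat point.} The theorems apply to the graph of $\varphi(\xi)=e^{-1/|\xi|}$ over the unit ball, and this graph shows that their thresholds are optimal. Let $\rho$ be small and $h=e^{-1/\rho}$. On the shell $\rho-\rho^2\le|\xi|\le\rho$ one has $\varphi\le h$ and $|H_\varphi|\gtrsim h^d$. Take $\hat f(\xi,\xi_n)=\psi(\xi,\xi_n/h)$, where $\psi\in C_0^\infty$ equals $1$ on $[-1,1]^n$. Then $\|f\|_p=Ch^{1/q}$. A bound from $L^p$ to $L^b(|K|^\gamma dS)$ therefore implies
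\[
h^{d\gamma}\rho^{d+1}\lesssim h^{b/q}.
\]
Letting $\rho\to0$ gives $\gamma\ge b\theta/2$. This is $1/(n+3)$ for $b=p$, and $1/(n+1)$ for $b=2$.

\medskip
\noindent\textbf{Example 2: dispersive equations in three space dimensions.} Strichartz estimates weighted by a power of the Hessian determinant were studied by Kenig, Ponce and Vega \cite{KPV}. For \emph{every} real polynomial $P$ on $\R^3$ and every $\beta>0$, we have
\begin{equation}\label{str}
\big\||H_P(D)|^{1/10}e^{itP(D)}u\big\|_{L^{10/3}([0,1]\times\R^3)}\le C_{P,\beta}\|u\|_{H^\beta}.
\end{equation}
Indeed, in Case II the bound \eqref{HY} gives $\mathcal A\lesssim\V^\theta$. With Proposition \ref{main}, it follows that $\mathcal A\lesssim\V^\eps$ for all values of $\V$. Suppose that $\hat u$ is supported in a box $B$. Summing over the dyadic values of $|H_P|$, we get
\[
\big\||H_P(D)|^{1/10}e^{itP(D)}u\big\|_{L^{10/3}([0,R]\times\R^3)}\le C\Big(R^{3/2}|B|\sup_B|H_P|^{1/2}\Big)^{\eps}\|u\|_2,
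\]
where $C$ depends only on $\eps$ and the degree of $P$. A dyadic decomposition in $|\xi|$ gives \eqref{str}.

\appendix
\section{Hypersurfaces of constant rank}\label{appA}
We recall the $\ell^q$ decoupling theorem for quadratic forms of arbitrary signature. Our exponent satisfies its hypothesis $2\le q\le2(s+2)/s$ whenever $1\le s\le d$.

\begin{thm}[Bourgain--Demeter \cite{BD}]\label{bd}
Let $M$ range in a compact set of invertible symmetric $s\times s$ matrices, and let $C\ge1$, $\beta>0$ and $0<\kappa<1$. Let $y_j$ be $\kappa^{1/2}$-separated points with $|y_j|\le C$. If $f_j\in L^q(\R^{s+1})$ has spectrum in
\[
\{(y,\omega):\ |y-y_j|\le C\kappa^{1/2},\ |\omega-\langle My,y\rangle|\le C\kappa\},
\]
then, uniformly in $\kappa$,
\[
\Big\|\sum f_j\Big\|_q\lesssim\kappa^{-\beta-s\theta/2}\Big(\sum\|f_j\|_q^q\Big)^{1/q}.
\]
\end{thm}
By Fubini's theorem, the $f_j$ may depend on further variables, with no restriction on the spectrum in those variables.

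Let $h$ be smooth near a point of $\R^m$, $m\le d$, with a Hessian of constant rank $s\ge1$. After a rotation, write $\xi=(u,z)\in\R^s\times\R^{m-s}$ with $\partial_u^2h$ invertible. Then $v=\partial_uh$ and $z$ are local coordinates, which we restrict to a small cube. Put $h^*(v,z)=v\cdot u-h(u,z)$. We have
\[
u=\partial_vh^*,\qquad\partial_zh=-\partial_zh^*,\qquad M:=\partial_v^2h^*=(\partial_u^2h)^{-1}.
\]
The matrix $-\partial_z^2h^*$ is the Schur complement of $\partial_u^2h$ in $\operatorname{Hess}h$, so it vanishes. Thus $h^*$ is affine in $z$, and $\nabla h$ depends only on $v$. For fixed $v_0$, the functions
\begin{equation}\label{yl}
y=u-\partial_vh^*(v_0,z),\qquad\ell=v_0\cdot u-h^*(v_0,z)
\end{equation}
are affine in $\xi$, and $(y,z)$ are coordinates with Jacobian $1$. With $w=v-v_0$, Taylor's formula gives
\begin{equation}\label{tay}
y=M(v_0,z)w+O(|w|^2),\qquad h-\ell=\tfrac12\langle M(v_0,z)w,w\rangle+O(|w|^3).
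\end{equation}
The next lemma is proved by the iteration of Pramanik and Seeger \cite{PS}.

\begin{lem}\label{plank}
Let $\operatorname{Hess}h$ have constant rank $s\ge0$ near a point of $\R^m$, $m\le d$. This point has a neighbourhood $W$ such that, for every $\beta>0$ and for a sequence of values $\delta\to0$, there is a finite partition of $W$ into sets $\tau$ with the following properties.
\begin{enumerate}
\item Each $\tau$ lies in a box of volume $O(\delta^{s/2})$, and $h$ is within $O(\delta)$ of an affine function on $\tau$.
\item If $f_\tau\in L^q(\R^{m+1})$ has spectrum in $\{\xi\in\overline\tau,\ |\omega-h(\xi)|\le\delta\}$, then
\[
\Big\|\sum f_\tau\Big\|_q\le C_\beta\,\delta^{-\beta-s\theta/2}\Big(\sum\|f_\tau\|_q^q\Big)^{1/q}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
If $s=0$, then $h$ is affine and one set suffices. Otherwise let $W$ be a cube in the coordinates $(v,z)$. Side lengths below are measured in units of its side. Let $J$ and $\kappa^{-1/2}$ be large integers, and put $\delta=\kappa^{J+2}$. The sets $\tau$ are the products of a cube of side $\delta^{1/2}$ in $v$ and a cube of side $\kappa$ in $z$. Property 1 follows from \eqref{tay}.

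For property 2, first split $W$ into cubes of side $\kappa$, at a cost of at most $\kappa^{-m}$. Now consider a piece on which $v$ is in a cube of side $\lambda=\kappa^{1+j/2}$, with $0\le j<J$, and $z$ is in a cube of side $\kappa$. Let $(v_0,z_0)$ be its centre, and put $M_0=M(v_0,z_0)$ and $y'=M_0^{-1}y$. Since $\lambda\le\kappa$ and $\delta\le\kappa\lambda^2$, the spectrum over this piece satisfies, by \eqref{tay},
\[
y'=v-v_0+O(\kappa\lambda),\qquad\omega-\ell=\tfrac12\langle M_0y',y'\rangle+O(\kappa\lambda^2).
\]
Apply Theorem \ref{bd} in the affine variables $(y'/\lambda,(\omega-\ell)/\lambda^2)$, with $z$ as an additional variable. It decouples the piece into cubes of side $\kappa^{1/2}\lambda$ in $v$, at a cost $C_\beta\kappa^{-\beta/2-s\theta/2}$. After $J$ steps the total cost is at most
\[
C_\beta^J\,\delta^{-m/(J+2)-\beta/2-s\theta/2}.
\]
Fix $J\ge2m/\beta$ and let $\kappa\to0$.
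\end{proof}

\section{Stationary phase at large times}
\begin{lem}\label{stat}
Let $\varphi$ be smooth near $Q$ and let $0<\eta<1$. There are $k$ and $c>0$ with the following property. For every small $\sigma$ and every cube $Q'$ of side $\sigma^\eta$ that meets $Q$, there are $P\in\mathcal P_k$ and $\chi\in C_0^\infty(2Q')$ such that $\chi=1$ on $Q'\cap\{|H_\varphi|\ge\sigma\}$ and $(\varphi,\chi)$ is a continuation of $(P,c\sigma,\sigma^{-20})$.
\end{lem}
\begin{proof}
Take a Taylor polynomial $P$ with $\|\varphi-P\|_{C^2(3Q')}\le\sigma^{20}$. Its degree can be chosen to depend only on $\eta$. Let $\chi$ be the product of a cutoff adapted to $Q'$ and a function of $H_\varphi/\sigma$ that vanishes when $|H_\varphi|\le\sigma/2$ and equals $1$ when $|H_\varphi|\ge\sigma$. Then $|\partial^\alpha\chi|\lesssim\sigma^{-|\alpha|}$, and $|H_P|\ge\sigma/4$ on $\supp\chi$. It remains to prove that
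\[
|E_\varphi\chi(t,x)|\lesssim\sigma^{-1/2}|t|^{-d/2}\qquad\text{for }|t|\ge\sigma^{-20}.
\]

Put $\Phi=\varphi+x\cdot\xi/t$. Let $\mathcal C$ be the set of critical points of $\Phi$ within distance $c_1\sigma$ of $\supp\chi$, where $c_1$ is small. Within distance $2c_1\sigma$ of $\supp\chi$ we have $|H_\varphi|\ge\sigma/4$, and hence $\|(\operatorname{Hess}\varphi)^{-1}\|\lesssim\sigma^{-1}$. The inverse function theorem, on balls of radius comparable to $\sigma$, shows that the points of $\mathcal C$ are at mutual distances $\gtrsim\sigma$, and that
\[
|\nabla\Phi(\xi)|\gtrsim\sigma\min\big(\operatorname{dist}(\xi,\mathcal C),\sigma\big)\qquad\text{on }\supp\chi .
\]
It also gives a nondegenerate critical point of $P+x\cdot\xi/t$ within $O(\sigma^{19})$ of each point of $\mathcal C$. By B\'ezout's theorem, $\#\mathcal C\le(k-1)^d$.

Let $\rho=|t|^{-2/5}\le\sigma^8$, and cut off the integral smoothly at distance $\rho$ from each point of $\mathcal C$. On the outer part $|\nabla\Phi|\gtrsim\sigma\rho$. Each integration by parts gains a factor $(|t|\sigma^2\rho^2)^{-1}\le|t|^{-1/10}$, so this part is $O(|t|^{-d/2})$.

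Near $\xi_*\in\mathcal C$, absorb the cubic remainder of the phase into the amplitude. Up to a factor of modulus one, the integral becomes
\[
\int e^{it\langle\operatorname{Hess}\varphi(\xi_*)w,w\rangle/2}\,b(w/\rho)\,dw .
\]
Since $|t|\rho^3\le1$ and $\rho\le\sigma$, the function $b$ stays in a bounded subset of $C_0^\infty$. The formula for the Fourier transform of a Gaussian bounds this integral by
\[
C|t|^{-d/2}|H_\varphi(\xi_*)|^{-1/2}\|\hat b\|_1\lesssim\sigma^{-1/2}|t|^{-d/2}.
\]
Summing over $\mathcal C$ completes the proof.
\end{proof}

\end{document}
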